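\documentclass[a4paper]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumitem,hyperref}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\RR}{\mathbb{R}}
\newcommand{\FF}{\mathbb{F}}
\newcommand{\LL}{\mathcal{L}^\chi}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\hR}{\widehat{R}}
\newcommand{\hC}{\widehat{C}}
\newcommand{\dd}{\mathrm{d}}
\DeclareMathOperator{\lk}{lk}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\FC}{FC}
\DeclareMathOperator{\FP}{FP}
\DeclareMathOperator{\F}{F}
\newtheorem{teo}{Theorem}[section]
\newtheorem{dfn}[teo]{Definition}
\newtheorem{prop}[teo]{Proposition}
\newtheorem{lem}[teo]{Lemma}
\newtheorem{corol}[teo]{Corollary}
\theoremstyle{definition}
\newtheorem{exam}[teo]{Example}
\setlist[enumerate]{label=\textup{\roman*)}}

\title[Homotopical Sigma-invariants of Artin groups]{On the homotopical Sigma-invariants of Artin groups}
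\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove the Bestvina--Brady theorem for every Artin group: the kernel of the character sending each standard generator to $1$ is finitely presented if and only if the nerve is simply connected. Using the $K(\pi,1)$-conjecture, recently proved in general, we also compute the homotopical invariant $\Sigma^\infty$ of every Artin group, and $\Sigma^n$ for $n\geq 3$ whenever no label is $4$ or $6$. The case $n=2$ is obtained for all characters without resonances, and for all characters of even Artin groups of $\FC$-type without those two labels. The main tools are a retraction of the punctured Deligne complex onto the nerve, built from a categorical action, and a nonpositively curved complex of groups.
\end{abstract}

\maketitle

\section{Introduction}

The Sigma-invariants $\Sigma^n(G)$ and $\Sigma^n(G,\ZZ)$ of Bieri, Neumann, Strebel and Renz \cite{BNS,BR,Renz} are sets of classes of characters $\chi:G\to\RR$. They decide which subgroups containing the commutator subgroup $G'$ are of type $\F_n$ and of type $\FP_n$, respectively. The two families can differ, and the standard examples come from right-angled Artin groups. For such a group, Bestvina and Brady \cite{BB} showed that the kernel of the character with value $1$ on all generators is of type $\FP_n$ exactly when the defining flag complex is $(n-1)$-acyclic, and is finitely presented exactly when this complex is simply connected. Meier, Meinert and VanWyk \cite{MMVW} then computed all the invariants of these groups in terms of links.

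Let now $\Gamma$ be any finite simple graph, with vertex set $V$ and edges labeled by integers $\geq2$. We write $A_\Gamma$ for its Artin group, and $A_T$, $W_T$ for the Artin and Coxeter groups generated by $T\subseteq V$. The set $T$ is \emph{spherical} if $W_T$ is finite. The spherical sets are the simplices of the \emph{nerve} $L$.

Blasco-Garc\'ia, Cogolludo-Agust\'in and Mart\'inez-P\'erez \cite{BCM} found sufficient conditions for membership in the Sigma-invariants of an even Artin group of $\FC$-type, and left their necessity open. Escart\'in-Ferrer and Mart\'inez-P\'erez \cite{EM} extended these conditions to Artin groups satisfying the $K(\pi,1)$-conjecture and obtained the homological half of the Bestvina--Brady theorem. Escart\'in-Ferrer \cite{E} conjectured a description of $\Sigma^2$ and proved it for $2$-dimensional and for coherent Artin groups. The general obstructions in these papers are homological, so they cannot detect a perfect fundamental group. Likewise, the homotopical results of \cite{AEM} take simple connectivity as a hypothesis. The purpose of this paper is to supply the missing obstruction.

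\begin{teo}\label{teo:BB}
Let $A_\Gamma$ be any Artin group and let $B_\Gamma$ be the kernel of the character $A_\Gamma\to\ZZ$ sending every vertex to $1$. Then $B_\Gamma$ is finitely presented if and only if $L$ is simply connected. If $A_\Gamma$ satisfies the $K(\pi,1)$-conjecture and $n\geq2$, then $B_\Gamma$ is of type $\F_n$ if and only if $L$ is $(n-1)$-connected.
\end{teo}

When the edges with odd label connect all the vertices, $B_\Gamma$ is the commutator subgroup. The $K(\pi,1)$-conjecture is a theorem of Charney and Davis \cite{CD} in $\FC$-type, and it has been proved for all Artin groups in the recent preprint \cite{OAI}. We keep it as a hypothesis to show where it is used.

To treat an arbitrary character $\chi$ we need some terminology. A spherical set $\Delta$ is \emph{dead} if $\chi$ vanishes on the center of $A_\Delta$. Thus $\emptyset$ is dead, and a vertex $v$ is dead if $\chi(v)=0$; the other vertices are \emph{living}. Every spherical set $T$ has a largest dead subset $T^\dagger$ (Lemma~\ref{lem:dead}). For $\Delta$ dead, consider the simplicial complex
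\[
\lk^\chi(\Delta)=\{T\setminus\Delta\mid T\text{ spherical},\ T^\dagger=\Delta\},
\]
and call $\LL=\lk^\chi(\emptyset)$ the \emph{living complex}.

\begin{dfn}
The character $\chi$ satisfies the \emph{strong $n$-link condition} if $\lk^\chi(\Delta)$ is $(n-1-|\Delta|)$-acyclic for every dead $\Delta$ with $|\Delta|\leq n$. Here $(-1)$-acyclic means non-empty.
\end{dfn}

For even groups of $\FC$-type this is the condition of \cite{BCM}; compare \cite{EM} for the general case. A \emph{resonance} of $\chi$ is an irreducible dead set consisting of living vertices. It is an edge with even label $\geq4$, or of type $B_k$ or $F_4$. We call $\chi$ \emph{tame} if each of its resonances is an edge with label at least $8$. If no label of $\Gamma$ is $4$ or $6$, every character is tame.

\begin{teo}\label{teo:main}
Let $G=A_\Gamma$ satisfy the $K(\pi,1)$-conjecture, let $0\neq\chi:G\to\RR$ be a character and let $2\leq n\leq\infty$. Assume one of the following:
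\begin{enumerate}
\item $\chi$ has no resonances;
\item $n=\infty$;
\item $\chi$ is tame and $n\geq3$;
\item $\chi$ is tame and $G$ is even of $\FC$-type.
\end{enumerate}
Then $[\chi]\in\Sigma^n(G)$ if and only if $\chi$ satisfies the strong $n$-link condition and $\LL$ is simply connected.
\end{teo}

Case i) covers all characters when $2$ is the only even label, so it contains the homotopical theorem of \cite{MMVW}. Case ii) determines, in every Artin group, which subgroups above $G'$ are of type $\F_\infty$. Case iv) settles the homotopical problem for the groups of \cite{BCM} without labels $4$ and $6$, and proves the conjecture of \cite{E} for them. Outside these four cases we do not claim a description by links. However, from degree $4$ on, one fundamental group always accounts for the difference between the two families.

\begin{teo}\label{teo:compare}
If $G=A_\Gamma$ satisfies the $K(\pi,1)$-conjecture and $4\leq n\leq\infty$, then
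\[
\Sigma^n(G)=\{[\chi]\in\Sigma^n(G,\ZZ)\mid \LL\text{ is simply connected}\}.
\]
\end{teo}

Bestvina and Brady use geodesics in a CAT(0) complex to retract the complement of a vertex onto its link. In Section~\ref{sec:retraction} we build such a retraction for every Artin group, without a metric. We use the action on complexes over a zigzag algebra \cite{HK,KS}, in the form given by Heng and Licata \cite{HL} for arbitrary labels. Frames and weighted layers are the tools of \cite{OAI}; we use one frame per generator and a single layer, and quote no result of that paper other than its main theorem. Section~\ref{sec:novikov} proves the homological statements we need, refining the normalization of the Salvetti complex in \cite{BCM,EM}. For $n=2$ the retraction can lose information at a resonance. Section~\ref{sec:even} recovers it for even groups of $\FC$-type by branching a cube complex at some of its vertices, an idea we take from Leary \cite{Leary}. The theorems are deduced in Section~\ref{sec:proofs}.

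\section{Sigma-invariants}

Let $G$ be finitely presented and let $S(G)$ be the set of non-zero characters up to positive scalars. Let $Y$ be the Cayley $2$-complex of a finite presentation, and $Y_a$ the largest subcomplex whose vertices satisfy $\chi\geq a$. Then $[\chi]\in\Sigma^2(G)$ means that there is $\lambda\geq0$ such that, for all $a$, any two points of $Y_{a+\lambda}$ can be joined in $Y_a$ and every loop in $Y_{a+\lambda}$ is null-homotopic in $Y_a$. We put $\Sigma^\infty=\bigcap_n\Sigma^n$. The higher invariants will enter only through the next two results.

\begin{teo}[\cite{BR,Renz}]\label{teo:BR}
Let $G$ be of type $\F_n$, $2\le n<\infty$. Then $\Sigma^n(G)$ is open and equals $\Sigma^2(G)\cap\Sigma^n(G,\ZZ)$. A subgroup $N\geq G'$ is of type $\F_n$ if and only if $\Sigma^n(G)$ contains every $[\chi]$ with $\chi(N)=0$.
\end{teo}

The \emph{Novikov ring} $\hR$ of $\chi$ consists of the formal sums $\sum r_gg$, $r_g\in\ZZ$, having only finitely many non-zero terms below any given value of $\chi$.

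\begin{teo}[Sikorav, see \cite{Bieri}]\label{teo:Sikorav}
If $G$ is of type $\FP_n$, then $[\chi]\in\Sigma^n(G,\ZZ)$ if and only if $\mathrm{Tor}_i^{\ZZ G}(\hR,\ZZ)=0$ for $i\leq n$.
\end{teo}

We also need the following combination of \cite[Theorem 3.2]{MMVW} and \cite[Lemma 2.1]{MMVW2}.

\begin{teo}\label{teo:action}
Let $G$ act cocompactly on a simply connected simplicial complex. If each simplex stabilizer is of type $\F_\infty$ and has a central element on which $\chi$ is non-zero, then $[\chi]\in\Sigma^2(G)$.
\end{teo}

\section{Artin groups and their Sigma-invariants}

From now on $G=A_\Gamma$. Inverting all generators is an automorphism, so the invariants are symmetric under $\chi\mapsto-\chi$. By \cite{vdL}, each $A_T$ embeds in $G$. Let $V_0$ and $V_1$ be the sets of dead and of living vertices, and put $T_i=T\cap V_i$. Edges between $V_0$ and $V_1$ have even labels, so there are retractions $\rho_i:G\to A_{V_i}$, and $\chi=\chi\rho_1$. We write $L_1$ for the nerve of $A_{V_1}$.

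\subsection{Dead sets}
For $T$ spherical and irreducible, the center of $A_T$ is generated by the Garside element or its square \cite{BS,Deligne}. So if $\chi$ does not take both signs on $T$, then $T$ is dead if and only if $T\subseteq V_0$. Otherwise $T$ has two conjugacy classes of generators, with values $a$ and $b$ of opposite signs. Then $T$ is of type $I_2(2m)$, $B_k$ or $F_4$, and it is dead if and only if, respectively,
\begin{equation}\label{eq:dead}
a+b=0,\qquad a+(k-1)b=0,\qquad a+b=0.
\end{equation}
In type $B_k$, $a$ is the value on the class with one generator. A spherical set is dead if and only if its irreducible components are. In particular, if $\Delta$ is dead then $\Delta_0$ commutes with $\Delta_1$, and $\Theta\cup\Delta_1$ is dead for all $\Theta\subseteq\Delta_0$.

\begin{lem}\label{lem:dead}
\begin{enumerate}
\item Every spherical $T$ has a largest dead subset $T^\dagger$.
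\item If $T'\subseteq T$ and $t\in T\setminus T^\dagger$, then $(T'\cup\{t\})^\dagger=T'^\dagger$.
\item If $\Delta\subsetneq\Delta'\subseteq V_1$ are dead, then $|\Delta'|\geq|\Delta|+2$.
\end{enumerate}
\end{lem}
\begin{proof}
For i) and iii) we may work inside an irreducible spherical set $T$. If $\chi$ does not take both signs on $T$, the dead subsets are the subsets of $T_0$. Otherwise each component of a dead subset contains the unique edge with even label $\geq4$. By \eqref{eq:dead} there is at most one non-empty dead subset, except in type $F_4$ with $a+b=0$, where there are two, $B_2\subset F_4$. This gives i) and iii). Part ii) holds because $t$ lies in no dead subset of $T$.
\end{proof}

\begin{lem}\label{lem:pi1}
Assume that, for $\Delta\subseteq V_1$ dead, $\lk^\chi(\Delta)$ is $0$-acyclic when $|\Delta|=2$ and non-empty when $|\Delta|=3$. Then $\LL\subseteq L_1$ induces isomorphisms on $\pi_0$ and $\pi_1$.
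\end{lem}
\begin{proof}
Take the non-empty dead sets $\Delta\subseteq V_1$ by increasing size, and each time add the simplices $T$ with $T^\dagger=\Delta$. This attaches the contractible complex $\Delta\star\lk^\chi(\Delta)$ along $\partial\Delta\star\lk^\chi(\Delta)$. As $|\Delta|\geq2$, the latter is simply connected by hypothesis.
\end{proof}

\subsection{Coset posets}
The \emph{Deligne complex} $D$ is the realization of the poset of cosets $gA_T$ with $T$ spherical. It is simply connected, since $G$ is the direct limit of these $A_T$ and the fundamental domain is a cone \cite[II.12]{BH}. The next argument is that of \cite{BCM,EM}. We include it to show that it needs no asphericity.

\begin{prop}\label{prop:suff}
If $\chi$ satisfies the strong $2$-link condition and $\LL$ is simply connected, then $[\chi]\in\Sigma^2(G)$.
\end{prop}
\begin{proof}
By Theorem~\ref{teo:action}, it suffices to see that the full subcomplex of $D$ on the cosets $gA_T$ with $T$ not dead is simply connected. We recover $D$ from it by adding the cosets $gA_\Delta$, $\Delta$ dead, by increasing $|\Delta|$. Each one cones off a join $Z\star|\mathcal J|$. Here $Z$ realizes the poset of proper standard cosets in $A_\Delta$, which is $(|\Delta|-2)$-connected \cite[Theorem 2.15]{Deligne}, and $\mathcal J$ is the poset of spherical $T\supseteq\Delta$ that are not dead.

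The face poset of $\lk^\chi(\Delta)$ embeds in $\mathcal J$. Its part below any $T\in\mathcal J$ is the face poset of a cone, by Lemma~\ref{lem:dead} ii). So $|\mathcal J|\simeq\lk^\chi(\Delta)$ by Quillen's fiber lemma. The hypotheses now make every join $Z\star|\mathcal J|$ simply connected, so $\pi_0$ and $\pi_1$ never change.
\end{proof}

In the other direction, let $Y$ be the Cayley complex of the standard presentation.

\begin{lem}\label{lem:loops}
Let $[\chi]\in\Sigma^2(G)$ and $a>0$, and let $v_0,\dots,v_l=v_0$ be an edge loop in $\LL$. There are powers $g_i$ of $v_i$, with $g_l=g_0$, and edge paths $\gamma_i$ in $Y_a$ from $g_{i-1}$ to $g_i$ with labels in $\{v_{i-1},v_i\}$, such that $\gamma_1\cdots\gamma_l$ is null-homotopic in $Y_a$.
\end{lem}
\begin{proof}
The edge $\{v_{i-1},v_i\}$ is not dead, so its group has a central element $z_i$ with $\chi(z_i)>0$. Fix a word for $z_i$, and choose the $g_i$ with $\chi(g_i)$ large. Let $\gamma_i$ read $z_i^k$, then $g_{i-1}^{-1}g_i$, then $z_i^{-k}$. For large $k$ it stays in $Y_{a+\lambda}$.
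\end{proof}

\section{A retraction of the Deligne complex}\label{sec:retraction}

In this section $G$ is an arbitrary Artin group. Let $D^\circ$ be the full subcomplex of $D$ obtained by deleting the vertices $gA_\emptyset=\{g\}$ with $g\in G'$. For $T$ spherical, let $D^\circ_T$ be its full subcomplex on the cosets contained in $A_T$.

\begin{teo}\label{teo:retraction}
There is a continuous map $f:D^\circ\to L$ sending $D_T^\circ$ into the simplex $T$, for every non-empty spherical $T$.
\end{teo}

\subsection{The categorical action}
Let $m_{st}$ be the label of $\{s,t\}$, with $m_{st}=\infty$ if there is no such edge. For $m\geq3$ let $\mathcal T_m$ be the complex Temperley--Lieb category with loop value $2\cos(\pi/m)$, modulo negligible morphisms \cite[Chapter XII]{Turaev}. It is a spherical fusion category. Its simple objects $X_0=\mathbf1,\dots,X_{m-2}$ are self-dual and have positive dimension, $X_1$ has dimension $2\cos(\pi/m)$, and $X_i\otimes X_1\cong X_{i-1}\oplus X_{i+1}$, where $X_{-1}=X_{m-1}=0$.

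Let $\cC$ be the Deligne product of one copy of $\mathcal T_{m_{st}}$ for each pair with $3\leq m_{st}<\infty$ and two copies of $\mathcal T_4$ for each pair with $m_{st}=\infty$. We take $\cC$ strict and write $\dd$ for its dimension function. Let $X_{st}=X_{ts}$ be the object $X_1$ of the corresponding factor, or the product of both objects $X_1$ if $m_{st}=\infty$. Add a \emph{frame} $s^*$ for each $s\in V$, let $\tilde V$ be the set of vertices and frames, and put $X_{ss^*}=X_{s^*s}=\mathbf1$. All remaining $X_{st}$, including $X_{ss}$, are zero.

Define a symmetric form on $\RR^{\tilde V}$ by $B(\alpha_s,\alpha_t)=2\delta_{st}-\dd(X_{st})$. On $\RR^V$ this is the usual form of the Coxeter group, so $T\subseteq V$ is spherical if and only if $B$ is positive definite on $\RR^T$. We write $x[s]$ for the $s$-coordinate of $x$.

Let $\cZ$ be the following additive category. An object is a family $M=(M_s^j)$ of objects of $\cC$, with $s\in\tilde V$, $j\in\ZZ$, and almost all terms zero. We put $M\langle1\rangle_s^j=M_s^{j-1}$. A morphism $M\to N$ is a sum of maps in $\cC$ of the forms
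\[
M_s^j\to N_s^j,\qquad M_s^j\to N_t^{j-1}\otimes X_{st},\qquad M_s^j\to N_s^{j-2},
\]
said to have \emph{length} $0$, $1$ and $2$. Composition with a map of length $0$ is the obvious one. Two maps of length $1$, going from $s$ to $t$ and back to $s$, are composed by capping off $X_{st}\otimes X_{st}$. All other compositions vanish. Each $c\in\cC$ gives an additive functor $c\otimes-$ on $\cZ$ that preserves lengths.

The indecomposable objects are the shifts of the $P_{s,a}$, given by a simple object $a$ placed at $s$ in degree $0$. Let $\tilde\Gamma$ be the graph on the pairs $(s,a)$ in which $(s,a)$ and $(t,b)$ are adjacent if $\Hom(a,b\otimes X_{st})\neq0$. Such a space has dimension one. By duality and semisimplicity, the two arrows along an edge have non-zero composites in both orders. These composites have the same trace, since $\cC$ is spherical. After rescaling, every such composite at $(s,a)$ is $\mathrm{id}_a/\dd(a)$. Hence $\cZ$ is equivalent to the category of finitely generated graded projective modules over the zigzag algebra of $\tilde\Gamma$.

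Let $\mathcal K$ be the homotopy category of bounded cochain complexes over $\cZ$. For a vertex $i$ of $\tilde\Gamma$, the twist $\mathsf t_i$ sends $F$ to the cone of the evaluation map $\bigoplus_j\Hom^\bullet(P_i\langle j\rangle,F)\otimes P_i\langle j\rangle\to F$. We use the following facts from \cite{HK,KS}. The $\mathsf t_i$ are autoequivalences of $\mathcal K$. Both $\mathsf t_i$ and its inverse are cones that only add shifts of $P_i$. Up to isomorphism, $\mathsf t_i$ and $\mathsf t_j$ satisfy the braid relation of length $3$ if $i,j$ are adjacent, and commute otherwise.

For $s\in V$ put $\mathsf T_s=\prod_a\mathsf t_{s,a}$, a product of commuting twists. If $3\leq m_{st}<\infty$, the part of $\tilde\Gamma$ over $\{s,t\}$ is a disjoint union of paths with $m_{st}-1$ vertices. In the braid group on $m$ strands, the product of the odd generators and the product of the even generators satisfy the braid relation of length $m$ \cite[Lemma 5.8]{BS}. So $s\mapsto\mathsf T_s$ defines an action of $G$ on $\mathcal K$, up to isomorphism of functors.

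There are no maps between $P_{s,a}$ and shifts of $P_{s,b}$ for $a\neq b$. So $\mathsf T_s$ is the cone of the tautological map $\Theta_sM\to M$, where $\Theta_sM$ is the object
\[
M_s\oplus\bigoplus_t(M_t\otimes X_{st})\langle1\rangle\oplus M_s\langle2\rangle
\]
placed at $s$. This construction commutes with $c\otimes-$. Therefore
\begin{equation}\label{eq:equivariant}
g(c\otimes F)\cong c\otimes gF\qquad(g\in G,\ c\in\cC,\ F\in\mathcal K).
\end{equation}

\subsection{The layer zero}
Cancelling isomorphisms in the differential turns any complex into a homotopy equivalent \emph{minimal} one, whose differential $\partial=\partial_1+\partial_2$ has only components of lengths $1$ and $2$. It is unique up to isomorphism. We say that a term in cohomological degree $n$ and internal degree $j$ lies in \emph{layer} $n+j$. Then $\partial_1$ preserves layers, and $\partial_1^2=0$.

Put $E_s=P_{s^*,\mathbf1}$. The twists defining $\mathsf T_t$ add no terms at the frames, so the minimal complex of $gE_s$ has exactly one summand at a frame, namely $E_s$ in layer zero. Let $M_u\in\cC$ be the sum of its terms at $u$ in layer zero, and define
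\[
x_s(g)=\sum_{u\in V}\dd(M_u)\,\alpha_u\in\RR_{\geq0}^V.
\]

\begin{prop}\label{prop:vectors}
For all $g\in G$ and $s,t\in V$:
\begin{enumerate}
\item $x_s(1)=0$, and $x_s(gt)=x_s(g)$ if $t\neq s$;
\item $B(x_s(g),x_t(g))\geq x_s(g)[t]+x_t(g)[s]$;
\item if $x_s(g)[s]=0$, then $gE_s\cong E_s$ and $x_s(g)=0$;
\item if $x_s(g)=0$ for every $s$, then $g\in G'$.
\end{enumerate}
\end{prop}
\begin{proof}
i) If $t\neq s$ then $\Theta_tE_s=0$, so $\mathsf T_tE_s=E_s$.

ii) This is a version of Crawley-Boevey's formula for extensions over preprojective algebras \cite{CB}. Let $F,F'$ be the minimal complexes of $gE_s,gE_t$, with layers zero $(M_u)$ and $(M'_u)$. Fix a simple object $c$. Let $C^i$ be the space of maps of length $i$, of all cohomological degrees, from the layer zero of $F$ to that of $c\otimes F'$. The graded commutator with $\partial_1$ gives a complex $C^0\to C^1\to C^2$.

We claim that it is exact at $C^1$. A cycle $\varphi\in C^1$ of cohomological degree $n$ is a chain map $F\to c\otimes F'[n]\langle n-1\rangle$, because its composites with $\partial_2$ vanish. By \eqref{eq:equivariant}, the space of homotopy classes of such maps is
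\[
\Hom_{\mathcal K}(E_s,c\otimes E_t[n]\langle n-1\rangle).
\]
This is zero for $n\neq0$, and also for $n=0$ since there are no maps of length $1$ between frames. So $\varphi=[\partial,\eta]$ for some $\eta$. Taking components of length $1$ between the layers zero gives $\varphi=[\partial_1,\eta^0]$, where $\eta^0$ is the component of $\eta$ in $C^0$. The claim follows.

Thus the Euler characteristic
\[
2\sum_u\dim\Hom(M_u,c\otimes M'_u)-\sum_{u,v}\dim\Hom(M_u,c\otimes M'_v\otimes X_{uv})
\]
is non-negative. If $s=t$ and $c=\mathbf1$, it is positive because the identity is a cycle, and it is even because $X_{uv}$ is self-dual. So it is at least $2$ in that case. Multiply by $\dd(c)$, sum over $c$, and use $\sum_c\dd(c)\dim\Hom(M,c\otimes N)=\dd(M)\dd(N)$. We get
\[
B(x_s(g)+\alpha_{s^*},\,x_t(g)+\alpha_{t^*})\geq2\delta_{st},
\]
which expands to ii).

iii) A component of $\partial$ into or out of the summand $E_s$ involves either a term at $s$ in layer zero or a second summand at $s^*$. There are none, so $E_s$ splits off. But $gE_s$ is indecomposable.

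iv) By iii) and \eqref{eq:equivariant}, $g$ fixes every $P_{s^*,a}$. The Grothendieck group of $\mathcal K$ is free over $\ZZ[q^{\pm1}]$, where $q$ acts as $\langle1\rangle$. Let $K$ be the submodule spanned by the $P_{s,a}$ with $s\in V$. It is $G$-invariant. The graded Euler pairing is preserved by $g$, and pairing with $P_{s^*,a}$ reads off $q$ times the coefficient of $P_{s,a}$. Hence $g$ acts trivially on $K$.

Let $U\subseteq V$ be a union of conjugacy classes of generators. For each pair $s\in U$, $t\notin U$ with $m_{st}>2$, select one of the factors of $\cC$ assigned to it. This factor is some $\mathcal T_m$ with $m$ even. Let $|a|$ be the sum of the indices of the simple object $a$ in the selected factors. Put $\epsilon(s,a)=-(-1)^{|a|}$ for $s\in U$, and $\epsilon(s,a)=(-1)^{|a|}$ for $s\in V\setminus U$. Adjacent vertices have the same sign, so the splitting $K=K^+\oplus K^-$ by signs is invariant. The twist $\mathsf t_i$ has determinant $-q^2$ on the summand containing $P_i$ and is the identity on the other.

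Comparing the two determinants of $g$, we see that the character $s\mapsto\sum_a\epsilon(s,a)$ vanishes on $g$. As $\sum_{i=0}^{m-2}(-1)^i=1$ for $m$ even, this character is a positive multiple of the one with value $-1$ on $U$ and $1$ elsewhere. These characters span $\Hom(G,\RR)$ as $U$ varies, and $G/G'$ is torsion-free. So $g\in G'$.
\end{proof}

\subsection{The retraction}
\begin{proof}[Proof of Theorem~\ref{teo:retraction}]
For $x\in\RR^V_{\geq0}$ let $T(x)=\{s\in V\mid B(x,\alpha_s)>0\}$. This set lies in the support of $x$. It is spherical: the symmetric matrix $\big(x[s]\,x[t]\,B(\alpha_s,\alpha_t)\big)_{s,t\in T(x)}$ has non-positive entries off the diagonal and positive row sums, so it is positive definite. Let $\Omega=\{x\in\RR_{\geq0}^V\mid B(x,x)>0\}$. For $x\in\Omega$ the set $T(x)$ is non-empty. So barycentric coordinates proportional to $\max\{B(x,\alpha_s),0\}$ define a continuous map $r:\Omega\to L$, and $r(x)$ lies in the simplex $T(x)$.

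For a vertex $gA_T$ of $D^\circ$, the vector $x(gA_T)=\sum_{s\notin T}x_s(g)$ is well defined by Proposition~\ref{prop:vectors} i). Put $\Phi(gA_T)=x(gA_T)$ if this is non-zero. Otherwise $T\neq\emptyset$ by part iv), and we put $\Phi(gA_T)=\sum_{t\in T}\alpha_t$. Extend $\Phi$ linearly over simplices.

We check that a simplex with smallest coset $gA_{T'}$ and largest coset $gA_T$ is sent into $\Omega$. If $x(gA_T)\neq0$, its image consists of non-zero combinations $\sum\lambda_sx_s(g)$ with $\lambda_s\geq0$. These lie in $\Omega$ by parts ii) and iii). If $x(gA_T)=0$, then $x_s(g)=0$ for $s\notin T$, so by part ii) every $x_t(g)$ is supported in $T$. The image then lies in $\RR^T_{\geq0}\setminus\{0\}\subseteq\Omega$.

Set $f=r\Phi$. For $g\in A_T$ we have $x_s(g)=0$ whenever $s\notin T$. As above, $\Phi(D_T^\circ)\subseteq\RR^T_{\geq0}$, so $f(D_T^\circ)$ lies in the simplex $T$.
\end{proof}

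\begin{corol}\label{cor:nec}
If $[\chi]\in\Sigma^2(G)$, then $L_1$ is connected and every loop in $\LL$ is null-homotopic in $L_1$.
\end{corol}
\begin{proof}
The complex $Y$ is regular, with cells $(g,T)$ for $g\in G$ and $T$ spherical of size at most $2$. The rule $(g,T)\mapsto\rho_1(g)A_{T_1}$ is a poset map, so it sends the barycentric subdivision of $Y$ to the Deligne complex of $A_{V_1}$. A vertex $g$ of $Y_a$, $a>0$, has $\chi(\rho_1(g))>0$. So the image of $Y_a$ avoids the deleted vertices, and Theorem~\ref{teo:retraction} gives a map $Y_a\to L_1$.

This map sends the powers of a living vertex $v$ that lie in $Y_a$ to $v$. Suitable powers of any two living vertices can be joined in $Y_a$, so $L_1$ is connected. The path $\gamma_i$ of Lemma~\ref{lem:loops} is sent to a path from $v_{i-1}$ to $v_i$ inside the edge between them. Hence the loop $v_0,\dots,v_l$ is null-homotopic in $L_1$.
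\end{proof}

\section{Homology with Novikov coefficients}\label{sec:novikov}

In this section $G$ satisfies the $K(\pi,1)$-conjecture. For $w$ in the Coxeter group let $a_w\in G$ be its positive lift. For spherical sets $T'\subseteq T$ put $Q_T^{T'}=\sum(-1)^{l(w)}a_w$, where $w$ runs over the shortest representatives of the cosets $wW_{T'}$ in $W_T$. Put $Q_T=Q_T^\emptyset$. Then $Q_T^{T'}Q_{T'}^{T''}=Q_T^{T''}$.

The groups in Theorem~\ref{teo:Sikorav} are computed by the Salvetti complex $\hC$ of free left $\hR$-modules \cite{DS}. It has one generator $\sigma_T$ of degree $|T|$ for each spherical $T$, and
\[
\partial\sigma_T=\sum_{T'}[T:T']\,Q_T^{T'}\sigma_{T'},
\]
where $T'$ runs over the facets of the simplex $T$ and $[T:T']$ is the incidence number.

\subsection{A change of basis}
\begin{lem}
Each $Q_T^{T^\dagger}$ is a unit of $\hR$. In the basis $\tau_T=(Q_T^{T^\dagger})^{-1}\sigma_T$,
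\begin{equation}\label{eq:tau}
\partial\tau_T=\sum_{T'}[T:T']\,Q_{T^\dagger}^{T'^\dagger}\tau_{T'}.
\end{equation}
\end{lem}
\begin{proof}
The formula follows from the first claim, which we prove by induction on $|T|$. We may assume $\Delta=T^\dagger\neq T$. The subsets of $T$ span a complex computing $\mathrm{Tor}^{\ZZ A_T}(\hR,\ZZ)$, by \cite{Deligne}. It is acyclic: if $z$ is central in $A_T$ and $\chi(z)>0$, then $1-z$ acts on its homology both as zero and invertibly.

The subsets $T'$ not containing $\Delta$ span a subcomplex, where \eqref{eq:tau} holds by induction. Filter it by $|T'^\dagger|$. By Lemma~\ref{lem:dead} ii), the quotients are sums of augmented chain complexes of cones, so this subcomplex is acyclic. Hence so is the quotient spanned by the sets $\Delta\subseteq T'\subseteq T$.

In this quotient, the $\tau_{T'}$ with $T'\neq T$ span the augmented chain complex of the boundary of the simplex $T\setminus\Delta$. Its top cycles form a free module on $y=\sum[T:T']\tau_{T'}$, and $\partial\sigma_T=Q_T^\Delta y$. So right multiplication by $Q_T^\Delta$ is bijective on $\hR$, and $Q_T^\Delta$ is a unit.
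\end{proof}

Filtering $\hC$ by $|T^\dagger|$, the quotients are sums of the augmented chain complexes of the $\lk^\chi(\Delta)$, shifted by $|\Delta|+1$. This recovers the sufficient condition of \cite{BCM,EM}.

\begin{corol}\label{cor:homsuff}
The strong $n$-link condition implies $[\chi]\in\Sigma^n(G,\ZZ)$.
\end{corol}

\subsection{Two auxiliary functions}
Let $\FF$ be an algebraically closed field.

\begin{lem}\label{lem:zeta}
Let $\Delta\subseteq V_1$ be dead. There is a homomorphism $\zeta:A_\Delta\to\FF^\times$ such that the ring map $\ZZ A_\Delta\to\FF[t^\RR]$, $g\mapsto\zeta(g)t^{\chi(g)}$, kills $Q_\Delta^T$ for all $T\subsetneq\Delta$.
\end{lem}
\begin{proof}
We may assume $\Delta$ irreducible. Send the two classes of generators to $-p$ and $-q$. Then $Q_T$ goes to the Poincar\'e polynomial of $W_T$ in $\ZZ[p,q]$. Up to factors involving only one variable, that of $W_\Delta$ in types $I_2(2m)$, $B_k$ and $F_4$ is, respectively \cite{Mac},
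\[
\sum_{i=0}^{m-1}(pq)^i,\qquad\prod_{i=0}^{k-1}(1+pq^i),\qquad(1+pq)(1+p^2q)(1+pq^2)(1+p^2q^2)(1+p^3q^3).
\]
The respective factors $\sum_{i<m}(pq)^i$, $1+pq^{k-1}$ and $1+p^2q^2$ are coprime to the polynomials of all proper $T$. So they divide the image of each $Q_\Delta^T$. Each is a polynomial in one monomial, in which the power of $t$ cancels by \eqref{eq:dead}. Choose $\zeta$ so that this monomial becomes a root.
\end{proof}

\begin{lem}\label{lem:phi}
If $\chi$ is tame, there is a function $\phi:G\to\ZZ$ with $\phi(1)=1$ such that, for every resonance $e$, $g\in G$ and $b\in\RR$,
\[
\sum_{w\in W_e,\ \chi(a_w)=b}(-1)^{l(w)}\phi(ga_w)=0.
\]
\end{lem}
\begin{proof}
Let $\overline W$ be the Coxeter group obtained by replacing the label $2m_e$ of each resonance $e=\{u,v\}$ by $m_e\geq4$. It is a quotient of $G$. In $\ZZ\overline W$, the part of $Q_e$ with a given value of $\chi$ becomes a multiple of the sum of a coset of $\langle uv\rangle$. So it suffices to find $\phi$ on $\overline W$ with $\phi(1)=1$ and sum zero on all cosets $w\langle uv\rangle$.

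Write $w=w^ew_e$, with $w^e$ shortest in $w\overline W_e$. Call $w$ \emph{$e$-long} if $l(w_e)\geq m_e-1$. Such a $w$ makes negative all non-simple positive roots of $\overline W_e$. These include $\alpha_u+c_e\alpha_v$ and $c_e\alpha_u+\alpha_v$, where $c_e=2\cos(\pi/m_e)\geq\sqrt2$.

We claim that if $w$ is long for $e\neq e'$, then $e$ and $e'$ are disjoint and commute. Let $B$ denote here the form of $\overline W$. Two positive roots made negative by $w$ satisfy $B(\beta,\beta')>-2$, since otherwise infinitely many roots would be positive combinations of them. If $e=\{s,t\}$ and $e'=\{s,t'\}$, then
\[
B(\alpha_s+c_e\alpha_t,\alpha_s+c_{e'}\alpha_{t'})\leq2-c_e^2-c_{e'}^2\leq-2.
\]
If $e,e'$ are disjoint and $s\in e$, $s'\in e'$ do not commute, the roots above with coefficient $c_e$ at $s$ and $c_{e'}$ at $s'$ have product at most $-c_ec_{e'}\leq-2$. This proves the claim.

Both cosets of $\langle uv\rangle$ in $\overline W_e$ contain a long element. So there is a linear projection $\nu_e$ of $\ZZ\overline W_e$ onto the span of the elements that are not long, killing both coset sums. Extend it by $\nu_e(w)=w^e\nu_e(w_e)$. It sends $e$-long elements to combinations of shorter ones, and $\nu_e\nu_{e'}=\nu_{e'}\nu_e$ when $e,e'$ are disjoint and commute.

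Define a linear form $\phi$ by induction on length. Put $\phi(1)=1$, $\phi(w)=\phi(\nu_ew)$ if $w$ is $e$-long, and $\phi(w)=0$ otherwise. The choice of $e$ does not matter, since by induction and the claim
\[
\phi(\nu_ew)=\phi(\nu_{e'}\nu_ew)=\phi(\nu_e\nu_{e'}w)=\phi(\nu_{e'}w).
\]
Then $\phi=\phi\nu_e$ kills the coset sums.
\end{proof}

\subsection{Vanishing of the homology of links}
\begin{prop}\label{prop:homnec}
Let $[\chi]\in\Sigma^n(G,\ZZ)$ and let $\Delta$ be dead. Then
\[
\widetilde H_{j-1-|\Delta|}(\lk^\chi(\Delta);\ZZ)=0
\]
whenever $2j-|\Delta_1|\leq n$. If $\chi$ is tame, this holds whenever $j\leq n$.
\end{prop}
\begin{proof}
The links are finite, so it suffices to use coefficients in each algebraically closed field $\FF$. Let $C$ be the augmented chain complex of $L$ over $\FF$, with $T$ in degree $|T|$. For a convex family $\cI$ in the poset of dead sets, let $C[\cI]$ be the subquotient spanned by the $T$ with $T^\dagger\in\cI$. We must show $H_j(C[\Delta])=0$. Consider the families of dead sets
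\[
\cI=\{\Delta'\mid\Delta'_0\subseteq\Delta_0,\ \Delta'_1=\Delta_1\},\qquad
\cI^+=\{\Delta'\mid\Delta'_0\subseteq\Delta_0,\ \Delta'_1\supseteq\Delta_1\}.
\]
When proving the tame statement, take $\cI^+=\cI$ instead.

\emph{Step 1: the map $H_j(C[\cI])\to H_j(C[\cI^+])$ is zero for $j\leq n$.} In the tame case, let $V'$ be the set of living vertices outside $\Delta_1$ that commute with $\Delta_1$, and take $\phi$ from Lemma~\ref{lem:phi}. In the general case let $V'=\emptyset$ and $\phi=1$. Take $\zeta$ from Lemma~\ref{lem:zeta} for $\Delta_1$. Put $\psi(g)=\zeta(g')\phi(g'')$ if
\[
\chi(g)=0,\qquad\rho_0(g)\in A_{V_0\setminus\Delta_0},\qquad\rho_1(g)=g'g''\in A_{\Delta_1}\times A_{V'},
\]
and $\psi(g)=0$ otherwise. This extends to an additive map $\psi:\hR\to\FF$ with $\psi(Q_{\Delta_0})=1$. By Lemma~\ref{lem:zeta}, $\psi$ kills the right ideal $J=\sum_{T\subsetneq\Delta_1}Q_{\Delta_1}^T\hR$. It also kills $\hR Q_\Theta$ when $\Theta$ is a vertex of $V_0\setminus\Delta_0$ or, by Lemma~\ref{lem:phi}, a resonance in $V'$.

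Let $\overline C=\FF\otimes_\ZZ(\hC/J\hC)$. By Theorem~\ref{teo:Sikorav}, the free complex $\hC$ has a contraction in degrees $\leq n$. Hence $H_j(\overline C)=0$ for $j\leq n$. Define
\[
\iota:C[\cI]\to\overline C,\quad T\mapsto Q_\Delta^{T^\dagger}\tau_T,\qquad
\kappa:\overline C\to C[\cI^+],\quad r\tau_T\mapsto\psi(rQ_{T^\dagger}^{\Delta_1})\,T,
\]
where $\kappa(r\tau_T)=0$ if $T^\dagger\notin\cI^+$. We check with \eqref{eq:tau} that these are chain maps.

For $\iota$, a facet $T'$ with $T'^\dagger\notin\cI$ has $(T'^\dagger)_1\subsetneq\Delta_1$, so its coefficient $Q_\Delta^{T'^\dagger}$ lies in $J$. For $\kappa$, the only case to consider is $T^\dagger\notin\cI^+$ and $T'^\dagger\in\cI^+$. Then $T^\dagger$ contains $\Delta_1$ and a set $\Theta$ as above that commutes with $\Delta_1$. So $Q_{T^\dagger}^{\Delta_1}=Q_{T^\dagger}^{\Delta_1\cup\Theta}Q_\Theta$, and $\psi(rQ_{T^\dagger}^{\Delta_1})=0$.

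Finally $\kappa\iota(T)=\psi(Q_{\Delta_0})T=T$. So the inclusion factors through $\overline C$.

\emph{Step 2: induction.} We use descending induction on $|\Delta_1|$ and, for fixed $\Delta_1$, ascending induction on $|\Delta_0|$. We may assume $j\geq|\Delta|$, so $j\leq n$ in both cases.

If $\Delta'\in\cI^+\setminus\cI$, Lemma~\ref{lem:dead} iii) gives $2(j+1)-|\Delta'_1|\leq2j-|\Delta_1|$. Hence $H_{j+1}(C[\Delta'])=0$ by induction. So the map in Step 1 is injective, and $H_j(C[\cI])=0$. Also by induction, $H_{j-1}(C[\Delta'])=0$ for all $\Delta'\in\cI\setminus\{\Delta\}$. The exact sequence
\[
H_j(C[\cI])\to H_j(C[\Delta])\to H_{j-1}(C[\cI\setminus\{\Delta\}])
\]
completes the proof.
\end{proof}

\section{Even Artin groups of $\FC$-type}\label{sec:even}

In this section all labels are even and every clique of $\Gamma$ is spherical. Then two edges with label $>2$ in the same clique are disjoint, and $\LL$ is the flag complex of the graph on $V_1$ with the resonances removed. All cliques below lie in $V_1$.

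\begin{prop}\label{prop:even}
Let $\chi$ be tame and $\LL$ connected. If $[\chi]\in\Sigma^2(G)$, then $\LL$ is simply connected.
\end{prop}

\subsection{A cube complex}
Write $2m_e$ for the label of a resonance $e$, so $m_e\geq4$. Let $W'$ be the Coxeter group of the graph on $V_1$ with label $m_e$ on each resonance and $2$ on the other edges. Put $H=W'\times\RR$, and call the second coordinate the \emph{height}. There is a homomorphism $G\to H$ sending a living vertex $s$ to $(s,\chi(s))$ and the dead vertices to $1$. Put $\bar s=(s,|\chi(s)|)$.

We define a complex $K$ with vertex set $H$ and edges from $x$ to $x\bar s$. For a resonance $e=\{u,v\}$, the points $x(\bar u\bar v^{-1})^i$ and $x(\bar u\bar v^{-1})^i\bar u$ are the \emph{lower} and \emph{upper corners} of a $2m_e$-gon. For each clique $T$ and $x\in H$, there is a cell $(x,T)$ having $x$ as one of its lowest corners. It is the product of one such polygon for each resonance in $T$ and one edge for each remaining vertex of $T$. Different lowest corners give the same cell. Its corners are distinct, as one sees in the finite group $W'_T$. The \emph{height} of the cell is that of $x$.

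Divide each polygon into $m_e$ unit squares by joining its center to the \emph{upper} corners. This makes $K$ a cube complex. Its vertices are the centers of the cells $\beta$ whose clique $\Delta$ is a union of resonances, possibly empty. The link of such a vertex is the join of a cycle of length $m_e$ for each $e\subseteq\Delta$ with the \emph{normal link} $N_K$ of $\beta$.

The vertices of $N_K$ are the upward and downward directions $s^+,s^-$, and the directions $w_e$ from an upper corner to the center of a polygon. Here $s$ and $e$ lie outside $\Delta$ and form a clique with it. These vertices have \emph{supports} $\Delta\cup\{s\}$ and $\Delta\cup e$. A set $\omega$ of vertices is a simplex when the union $T(\omega)$ of their supports is a clique and $\omega$ meets each factor outside $\Delta$ as follows:
\[
\begin{array}{ll}
\text{an edge factor }s:&\{s^+\}\text{ or }\{s^-\};\\
\text{a polygon factor }e=\{u,v\}:&\{u^+,v^+\},\ \{w_e\},\ \{u^-,w_e\}\text{ or }\{v^-,w_e\}.
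\end{array}
\]
These conditions can be checked on pairs, so $N_K$ is flag. The simplex $\omega$ lies in a cell with clique $T(\omega)$. This cell is lower than $\beta$ exactly when $\omega$ contains some $s^-$ or $w_e$.

\subsection{Branching}
Let $\Pi=\pi_1(\LL)$, and choose a cocycle $c(s,t)\in\Pi$ on the oriented edges of $\LL$ that defines the universal cover. A \emph{lift} of a clique $T$ is a map $f:T\to\Pi$ with $f(t)=f(s)c(s,t)$ for all edges of $\LL$ in $T$. A \emph{sheet} of $T$ is an orbit of lifts under left multiplication by $\Pi$.

The part of $\LL$ in $T$ is the join of a simplex with one $0$-sphere for each resonance in $T$. So $T$ has exactly one sheet, with two exceptions. A resonance has $|\Pi|$ sheets, and a union of two resonances has at most one.

Call a cell of $K$ \emph{low} if its height is $\leq0$, and \emph{high} otherwise. Faces of high cells are high. Form $\tilde K$ by keeping the high cells and replacing each low cell by one copy for each sheet of its clique. A copy is attached to its high faces as before, and to its low faces by restricting the sheet. Subdivide $\tilde K$ into cubes as above.

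All cells containing a low point $x\in H$ are low. So the link of $x$ in $\tilde K$ consists of the pairs formed by a simplex $\omega$ and a sheet of $T(\omega)$. The pairs formed by $\omega$ and a lift of $T(\omega)$ make up a principal $\Pi$-cover of this link.

These covers define a complex of groups over the cube complex $\tilde K$, in the sense of \cite[III.$\mathcal C$]{BH}. The local group is $\Pi$ at the low points of $H$ and is trivial elsewhere. The twisting elements compare chosen lifts of the simplices of each link with those of their faces. The local development at a low point is the cone on the above cover.

\begin{lem}\label{lem:flag}
The links in all the local developments are flag simplicial complexes.
\end{lem}
\begin{proof}
Cycles of length $m_e\geq4$ are flag, so we only need to consider the normal link of a cell $\beta$ with clique $\Delta$. Pairwise adjacent vertices in it lie over the vertices of a simplex $\omega$ of $N_K$. We must show that they span exactly one simplex. Put $T=T(\omega)$.

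Suppose $\beta$ is low, and fix a lift of $\Delta$ in its sheet. The simplices of the developed normal link over $\omega$ correspond to the lifts of $T$ extending this one. The lifts carried by our vertices agree on overlaps. Their union is a lift, since every edge in $T$ lies in the support of a vertex or an edge of $\omega$. This settles the case.

Suppose $\beta$ is high. If the cell of $\omega$ is high there is nothing to prove, so let it be low. If $T$ is a resonance $e$, then $\Delta=\emptyset$ and $w_e\in\omega$. The sheet of our vertex over $w_e$ then determines the simplex.

Otherwise $T$ has at most one sheet, and we check that it has one. This is clear unless $T=e\cup e'$ is a union of two resonances. As the cell is lower than $\beta$, we may then assume $w_e\in\omega$. If $\Delta=e'$ or $w_{e'}\in\omega$, one of our vertices or edges already lies in a copy of this cell, so $T$ has a sheet. In the remaining case $e'=\{u',v'\}$ with $u'^+,v'^+\in\omega$. The cell of $w_e$ then has the same height as that of $\omega$, so our vertex over $w_e$ carries a sheet of $e$. By adjacency it extends over $u'$ and over $v'$, hence over $T$.

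It remains to see that the unique simplex over $\omega$ has the prescribed vertices. Only a low vertex $w_e$ with $\Delta=\emptyset$ can have several copies. Since $T\neq e$, it is joined to a vertex of $\omega$ whose support is not contained in $e$. The support of that edge has at most one sheet, which must be the restriction of the sheet of $T$. So the two copies of $w_e$ agree.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:even}]
By Lemma~\ref{lem:flag} and Gromov's criterion, the complex of groups is nonpositively curved. So it is developable over each component \cite[Theorem III.$\mathcal C$.4.17]{BH}, that is, its local groups inject into its fundamental group. Let $\tilde K^\circ$ be $\tilde K$ with the low points of $H$ removed. It follows that a loop in the link of $1\in H$ which is null-homotopic in $\tilde K^\circ$ has trivial monodromy in $\Pi$.

The map $G\to H$ extends to an equivariant map $Y\to K$. Indeed, a relator involving a dead vertex gives a backtracking path. The relator of an edge $\{s,t\}$ of $\LL$ gives a loop in a plane tiled by the squares of $\bar s$ and $\bar t$. The relator of a resonance gives the boundaries of two polygons. Heights change by a bounded amount on each cell. So for large $a$, the complex $Y_a$ is sent into the union of the high cells, which also lies in $\tilde K^\circ$.

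Take a loop $v_0,\dots,v_l$ in $\LL$ and the paths $\gamma_i$ of Lemma~\ref{lem:loops}. The plane through $1$ spanned by $\bar v_{i-1}$ and $\bar v_i$ lifts uniquely to $\tilde K$, and the height is linear on it. The image of $\gamma_i$ joins the two positive axes within the open half-plane of positive height. This half-plane is convex and contains no low point. So we can deform the image within it to the edge from $v_{i-1}^+$ to $v_i^+$ in the link of $1$, sliding the endpoints along the axes.

Hence the loop $v_0^+,\dots,v_l^+$ is null-homotopic in $\tilde K^\circ$. Its monodromy is the class of the original loop, which is therefore trivial in $\Pi$.
\end{proof}

\section{Proof of the main theorems}\label{sec:proofs}

\begin{proof}[Proof of Theorem~\ref{teo:main}]
If the strong $n$-link condition holds and $\LL$ is simply connected, then $[\chi]\in\Sigma^n(G)$ by Proposition~\ref{prop:suff}, Corollary~\ref{cor:homsuff} and Theorem~\ref{teo:BR}.

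Conversely, let $[\chi]\in\Sigma^n(G)$. In all four cases, Proposition~\ref{prop:homnec} gives the strong $n$-link condition. In particular $\LL$ is connected. In case i) we have $\LL=L_1$. In cases ii) and iii) we have $\pi_1(\LL)\cong\pi_1(L_1)$, by Lemma~\ref{lem:pi1} and the strong $3$-link condition. So in these three cases $\LL$ is simply connected by Corollary~\ref{cor:nec}. Case iv) is Proposition~\ref{prop:even}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:compare}]
Let $[\chi]\in\Sigma^4(G,\ZZ)$. Proposition~\ref{prop:homnec} applies for $j\leq2$ and all dead $\Delta$, and for $j=3$ when $|\Delta_1|\geq2$. This gives the strong $2$-link condition and the hypothesis of Lemma~\ref{lem:pi1}. By Proposition~\ref{prop:suff} and Corollary~\ref{cor:nec}, $[\chi]\in\Sigma^2(G)$ if and only if $\LL$ is simply connected. Now apply Theorem~\ref{teo:BR}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{teo:BB}]
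For this character the only dead set is $\emptyset$, so $\LL=L_1=L$. By Proposition~\ref{prop:suff} and Corollary~\ref{cor:nec}, which do not use the $K(\pi,1)$-conjecture, $[\chi]\in\Sigma^2(G)$ if and only if $L$ is simply connected. The first claim follows from Theorem~\ref{teo:BR} and the symmetry of the invariants. The second follows likewise from Theorem~\ref{teo:main} i) and the Hurewicz theorem.
\end{proof}

For Artin groups, this removes the hypothesis of simple connectivity from the homotopical dichotomy of \cite{AEM}.

\begin{corol}
Let $G=A_\Gamma$ satisfy the $K(\pi,1)$-conjecture and let $2\le n<\infty$. Then $\Sigma^n(G)$ is dense in $S(G)$ if $L$ is $(n-1)$-connected, and is empty otherwise.
\end{corol}
\begin{proof}
The characters whose only dead set is $\emptyset$ are dense. Apply Theorem~\ref{teo:main} i) to them, and recall that $\Sigma^n(G)$ is open.
\end{proof}

We end with a case that the retraction alone does not detect.

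\begin{exam}
Start with the graph $\{u,v\}\star\{a_0,a_1,a_2\}$, whose fundamental group is free of rank two. Attach finely triangulated discs to obtain a flag complex $M$ with $\pi_1(M)$ the alternating group of degree $5$, keeping the graph a full subcomplex. Let $\Gamma$ be the $1$-skeleton of $M$ with all labels $2$, together with an edge $\{u,v\}$ labeled $8$. Put $\chi(v)=-1$ and $\chi=1$ on the other vertices.

The only non-empty dead set is $\{u,v\}$, and its link is non-empty. As $\LL=M$ is $1$-acyclic, the strong $2$-link condition holds and $\ker\chi$ is of type $\FP_2$. The nerve $L=L_1$ is simply connected, so Corollary~\ref{cor:nec} gives no obstruction. Nevertheless $\ker\chi$ is not finitely presented, by Theorem~\ref{teo:main} iv).
\end{exam}

\end{document}
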